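\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cW{\mathcal W}\def\cR{\mathcal R}\def\cA{\mathcal A}
\def\p{\mathfrak p}\def\q{\mathfrak q}\def\g{\mathfrak g}
\def\GL{\mathrm{GL}}\def\Aut{\mathrm{Aut}}\def\Sym{\mathrm{Sym}}
\def\reg{\mathrm{reg}}\def\disc{\mathrm{disc}}\def\Gam{\boldsymbol\Gamma}

\title[Critical values of prehomogeneous zeta functions]{An algebraicity theorem for the critical values of zeta functions of prehomogeneous vector spaces}
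\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(G,V)$ be a reductive prehomogeneous vector space with finite generic stabilizer over an imaginary quadratic field. We study its Sato--Shintani zeta functions, with arbitrary congruence conditions, twisted by an algebraic infinity type. Under a condition on the stabilizers of singular points, every critical value is an algebraic multiple of an explicit monomial in $\pi$ and a CM period, and it satisfies a reciprocity law. This extends Damerell's theorem from Hecke $L$-functions to a class of Dirichlet series that includes the zeta functions counting cubic, quartic and quintic rings. The proof integrates an Eisenstein form over the noncompact locally symmetric space of $G$ and decomposes that cycle into modular symbols.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

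A basic problem about the zeta functions of prehomogeneous vector spaces, introduced by Sato and Shintani \cite{SS}, is to determine the arithmetic nature of their special values. When the group is a torus this is the problem of special values of Hecke $L$-functions. It was solved by Damerell \cite{Da} for an imaginary quadratic field; for extensions of such a field see \cite{Ha}, \cite{Co}, \cite{BCG} and \cite{KS}. For nonabelian groups there are results on zeta functions of self-dual cones \cite{Sat}, and on zeta functions that can be expressed through more familiar Dirichlet series, as in the work of Ibukiyama and Saito \cite{IS}. These do not reach the spaces that parametrize rings of rank $3$, $4$ and $5$ (\cite{Sh}, \cite{WY}, \cite{Bh}). Over $\Q$ the cubic zeta function is not a finite sum of Euler products \cite{Th}. To our knowledge no algebraicity theorem was known for the values of any of these three zeta functions, over any number field. This article proves one for all critical values over an imaginary quadratic field.

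\medskip

Here is the simplest new case. Let $\varpi=2\int_0^1(1-t^4)^{-1/2}dt$. Hurwitz \cite{Hu} showed that the sum of $x^{-4a}$ over the nonzero Gaussian integers is a rational multiple of $\varpi^{4a}$. We show that for every even $a\geq4$,
\begin{equation}\label{eq:gauss}
 \sum_{E}\frac{1}{\#\Aut(E)\ \disc(E)^{a}}\ \in\ \Q\cdot\frac{\varpi^{4a}}{\pi},
\end{equation}
where $E$ runs over the isomorphism classes of cubic rings over $\Z[i]$ with nonzero discriminant.

\medskip

For the general statement, let $K\subset\C$ be an imaginary quadratic field with CM period $\Omega$. Let $V$ be a $K$-vector space of dimension $N$, and $G\subset\GL(V)$ a connected reductive group of dimension $N$ that contains the scalars and has an open orbit $V^{\reg}$. The complement of $V^{\reg}$ is defined by a relative invariant $\Delta$ of degree $N$; in the three examples above it is the discriminant. Given relative invariants $P,Q$, a congruence condition $\Phi$, and an arithmetic group $\Gamma$ preserving $\Phi$ and $\overline Q/P$, put
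\begin{equation}\label{eq:zeta}
 \zeta_\Gamma(s,\Phi)=\sum_{x\in\Gamma\backslash V^{\reg}(K)}
 \frac{\Phi(x)}{\#\Gamma_x}\ \frac{\overline{Q(x)}}{P(x)}\ |\Delta(x)|^{-2s}.
\end{equation}
We call $(P,Q)$ \emph{critical} if $\Delta$ divides $P$. For a torus this is the usual condition for $s=0$ to be critical, with the CM type induced from $K$. We also impose a condition on the stabilizers of singular points (Definition~\ref{def:crit}), which holds for the cubic, quartic and quintic spaces. The main result, Theorem~\ref{thm:main}, says that $\zeta_\Gamma(s,\Phi)$ is holomorphic at $s=0$ and that, if $\Phi$ has algebraic values,
\begin{equation}\label{eq:intro}
 \zeta_\Gamma(0,\Phi)\ \in\ \overline{\Q}\cdot
 \frac{\Omega^{\deg P+\deg Q}}{\pi^{\,\deg Q+m}},
\end{equation}
where $m$ is the number of positive roots of $G$. It also describes the action of the Galois group of the Hilbert class field on these numbers. Values outside the region of convergence, including central values, are covered.

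\medskip

The proof starts from the Eisenstein form of degree $N-1$ on the symmetric space $X$ of $\mathrm{SL}_N(\C)$ constructed by Bergeron, Charollois and Garc\'ia \cite{BCG}, which is the closest earlier work. They integrate it over compact tori and obtain Hecke $L$-values. The symmetric space $Y$ of $G$ modulo scalars also has dimension $N-1$, and the integral over $\Gamma\backslash Y$ gives \eqref{eq:zeta}; see Proposition~\ref{prop:orbit}. When $G$ is nonabelian this cycle is not compact. Algebraicity of the Eisenstein class in ordinary cohomology (\cite{BCG}, \cite{KS}, \cite{Du}) then says nothing about the integral. We work instead relative to a part of the boundary, singled out by conditions at two auxiliary primes. The combinatorial lemma (Lemma~\ref{lem:comb}) shows that the relative homology is spanned by modular symbols, on which the integral is a polynomial in Eisenstein--Kronecker numbers. A local argument finally removes the auxiliary conditions.

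\medskip

We close by noting the limits of the theorem. By restriction of scalars it applies over every number field containing $K$, for infinity types that come from $K$. It says nothing about the zeta functions over $\Q$, about other CM types, or about spaces with generic stabilizer of positive dimension.

\section{\bf Preliminaries}

\subsection{Basic notation}\label{sec:notation}
Write $\cO$, $\A_f$ and $H\subset\C$ for the ring of integers, the finite adeles and the Hilbert class field of $K$. The symbol $|\cdot|$ is the ordinary modulus on $\C$, and $|\cdot|_f$ is the norm on finite ideles. Fix $\Omega\in\C^\times$ such that the invariants $g_2,g_3$ of the lattice $\Omega\cO$ lie in $H$. The letters $c,C$ denote positive constants that may change from line to line.

Let $(G,V)$ be as in the introduction, defined over $K$, with $N\geq2$. Fix a $K$-basis of $V$ and let $L$ be its $\cO$-span. Fix a $K$-basis $X_1,\dots,X_N$ of $\g=\mathrm{Lie}(G)$, and put
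\[
 \Delta(x)=\det(X_1x,\dots,X_Nx).
\]
Then $\Delta(gx)=\det(g)\Delta(x)$, and $V^{\reg}=\{\Delta\neq0\}$ is the set of vectors with finite stabilizer. These vectors are \emph{regular} and the others are \emph{singular}. A \emph{relative invariant} is a nonzero polynomial $P$ over $K$ with $P(gx)=\chi_P(g)P(x)$ for a character $\chi_P$. It is homogeneous, and $\chi_P$ determines it up to a scalar. A neat arithmetic subgroup of $G(K)$ acts freely on regular vectors and is killed by all $K$-rational characters.

Let $G_c\subset G(\C)$ be a maximal compact subgroup, with a fixed orientation. Let $\omega_G$ be the invariant holomorphic $N$-form with $\omega_G(X_1,\dots,X_N)=1$. Comparing with a Chevalley basis and using the volume formula of \cite{Ma}, we have
\begin{equation}\label{eq:PiG}
 \Pi_G:=\int_{G_c}\omega_G\ \in\ (2\pi i)^{N-m}\,\overline{\Q}^{\times},
 \qquad\text{and}\quad \Pi_G\in(2\pi i)^{N-m}K^\times\ \text{ if $G$ is split.}
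\end{equation}

Let $\cS$ be the space of locally constant, compactly supported complex functions on $V(\A_f)$, with $(g\Phi)(x)=\Phi(g^{-1}x)$. The Fourier transform $\widehat\Phi$ is a function on $V^*(\A_f)$. A \emph{subspace} of $V$ is always defined over $K$, and $W^\perp\subset V^*$ is the annihilator of $W$.

\subsection{Hermitian forms and reduction theory}
Let $X$ be the symmetric space of positive definite Hermitian forms on $V(\C)$ modulo scaling. We represent its points by forms $h$ of determinant one, linear in the first variable, and write $h(x)=h(x,x)$. The action is $(gh)(x)=h(g^{-1}x)$, up to scaling. Fix a $G_c$-invariant $h_0\in X$, and let $\ell(h)$ be the distance from $h_0$ to $h$. The orbit
\[
 Y=G(\C)h_0\simeq G(\C)/G_c\R_{>0}
\]
is a closed totally geodesic submanifold of dimension $N-1$.

The antilinear map $v\mapsto v^\flat=h_0(\cdot,v)$ satisfies $(gv)^\flat=\theta(g)v^\flat$, where $\theta$ is the Cartan involution of $G(\C)$ fixing $G_c$. Hence $V^*$ also has an open orbit, and we can speak of its regular and singular vectors.

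Let $0\neq W\neq V$ be a subspace. A form $h$ induces norms on $(V/W)(\C)$ and on $W^*(\C)$. Let $L_W$ be the image of $L$ in $V/W$, and put $L_W^*=\mathrm{Hom}_\cO(L\cap W,\cO)$. Let $\mu_W(h)$ and $\mu_W^*(h)$ be the lengths of the shortest nonzero vectors in these two lattices.

\begin{lemma}\label{lem:red}
Let $\Gamma\subset G(K)$ be arithmetic. There are a set $\mathfrak F\subset Y$ with $\Gamma\mathfrak F=Y$ and a finite set $\cW$ of nonzero proper subspaces such that:
\begin{enumerate}
\item for $W\in\cW$, all vectors of $W$ and of $W^\perp$, over any extension of $K$, are singular;
\item $\max_{W\in\cW}\mu_W(h)\mu_W^*(h)\geq ce^{c\ell(h)}$ for $h\in\mathfrak F$;
\item $h(x)\geq ce^{c\ell(h)}$ for $h\in\mathfrak F$ and all regular $x\in L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal $K$-split torus of $G$, and let $\mathfrak a$ be the space of its real cocharacters with trace zero on $V$. By reduction theory \cite[\S\S12, 15]{Bo}, we can choose $\mathfrak F$ within bounded distance of finitely many sets $\gamma\exp(\mathfrak a)h_0$, with $\gamma\in G(K)$. Translation by $\gamma$ preserves (1) and replaces $L$ by a commensurable lattice. So it suffices to treat $h=\exp(\lambda)h_0$, with $\lambda\in\mathfrak a$. Note that $\ell(h)\leq C|\lambda|$.

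For $\lambda\neq0$, let $V_{\geq0}$ and $V_{>0}$ be the sums of the weight spaces whose weight $w$ satisfies $w(\lambda)\geq0$ and $w(\lambda)>0$. If $x\in V_{\geq0}$, then $x'=\lim_{t\to\infty}\exp(-t\lambda)x$ exists and has infinite stabilizer. Thus $\Delta(x)=\Delta(x')=0$. The same argument applies in $V^*$ to $(V_{>0})^\perp$. The finitely many spaces $V_{>0}$ are nonzero and proper, so they form a set $\cW$ satisfying (1).

For $W\in\cW$, let $g_W(\lambda)$ be the minimum of $w(\lambda)-w'(\lambda)$ over the weights $w$ of $W$ and $w'$ of $V/W$. Then $\mu_W(h)\mu_W^*(h)\geq c\exp g_W(\lambda)$. The continuous function $\max_Wg_W$ is positive on the unit sphere of $\mathfrak a$, which gives (2). Similarly, a regular $x$ has a nonzero component of some weight with $w(\lambda)<0$, for every $\lambda\neq0$. There are finitely many sets of weights, so by compactness one can take $w(\lambda)\leq-c|\lambda|$. The nonzero components of vectors of $L$ have length bounded below, and (3) follows.
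\end{proof}

\section{\bf Zeta functions and criticality}

\subsection{Eisenstein--Kronecker numbers}
Let $\varphi$ be a locally constant, compactly supported function on $\A_f$, and let $a\geq0$ and $b\geq1$ be integers. The series $\sum_{x\in K^\times}\varphi(x)\bar x^ax^{-b}|x|^{-2s}$ extends to an entire function. Let $e_{a,b}(\varphi)$ be its value at $s=0$, and put
\[
 e^\natural_{a,b}(\varphi)=(2\pi i)^a\,\Omega^{-a-b}\,e_{a,b}(\varphi).
\]
An automorphism $\sigma\in\Aut(\C/H)$ acts $\cO$-linearly on the torsion points of the Weierstrass model of $\C/\Omega\cO$. It therefore acts by a unit $u_\sigma\in\widehat\cO^\times$. For a function $\Phi$ on $\A_f$ or on $V(\A_f)$, define
\[
 \Phi^\sigma(x)=\sigma\bigl(\Phi(u_\sigma^{-1}x)\bigr).
\]
We use Damerell's theorem in the following classical form.

\begin{prop}\label{prop:dam}
For $\sigma\in\Aut(\C/H)$ one has $\sigma(e^\natural_{a,b}(\varphi))=e^\natural_{a,b}(\varphi^\sigma)$.
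\end{prop}
\begin{proof}
By linearity and scaling by a rational integer, we may take $\varphi$ to be the characteristic function of $x_0+\widehat\cO$, with $x_0\in K$. We take $x_0=0$ if $x_0\in\cO$, and put $z_0=\Omega x_0$. For the lattice $\Omega\cO$, let $\pi A$ be the covolume, $e_2^*$ the regularized Eisenstein number of weight two, and $\vartheta(z)$ the Weierstrass sigma function multiplied by $\exp(-e_2^*z^2/2)$. By \cite[Theorem~1.17]{BK}, the number $e^\natural_{a,b}(\varphi)$ is, up to a factor in $K^\times$ independent of $x_0$, the coefficient of $z^{b-1}w^a$ in
\[
 e^{-w\bar z_0/A}\,\frac{\vartheta(z_0+z+w)}{\vartheta(z_0+z)\vartheta(w)}.
\]
This coefficient is a universal polynomial over $\Q$ in $g_2,g_3,e_2^*$ and, if $z_0\neq0$, in $\wp(z_0)$, $\wp'(z_0)$ and $(\vartheta'/\vartheta)(z_0)-\bar z_0/A$. One has $e_2^*\in H$. The addition formula for the Weierstrass zeta function expresses the last quantity rationally over $H$ in the coordinates of the multiples of the torsion point $z_0$; see \cite[Chapter~VI]{We}. So applying $\sigma$ replaces $x_0$ by $u_\sigma x_0$.
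\end{proof}

\subsection{Sato--Shintani zeta functions}
Fix relative invariants $P$ and $Q$, of degrees $k$ and $j$. Put
\[
 \nu=\chi_P\chi_Q,\qquad
 \chi(\gamma)=\overline{\chi_Q(\gamma)}/\chi_P(\gamma)\in K^\times\quad(\gamma\in G(K)).
\]

\begin{defn}\label{def:crit}
The pair $(P,Q)$ is \emph{critical} if $R=P/\Delta$ is a polynomial. It satisfies the \emph{stabilizer condition} if $\nu$ is nontrivial on the identity component of the stabilizer of every singular point of $V(\C)$.
\end{defn}

From now on $(P,Q)$ is critical. Using $v\mapsto v^\flat$, one sees that the stabilizer condition for $V$ implies the same condition for $V^*$.

For $\Phi\in\cS$, the series \eqref{eq:zeta} converges absolutely for $\mathrm{Re}(s)\gg0$; this is part of Proposition~\ref{prop:orbit}. Fix an arithmetic group $\Gamma_0$. With the usual index for commensurable groups, the function
\[
 \zeta(s,\Phi)=[\Gamma_0:\Gamma]^{-1}\zeta_\Gamma(s,\Phi)
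\]
is independent of $\Gamma$ and linear in $\Phi$. Conjugation by $G(K)$ preserves covolumes, and hence this index. Therefore
\begin{equation}\label{eq:equiv}
 \zeta(s,\gamma\Phi)=\chi(\gamma)\,|\det\gamma|_f^{s}\,\zeta(s,\Phi),\qquad\gamma\in G(K).
\end{equation}

\begin{exam}[Matrices]
Let $\GL_n$ act on $n\times n$ matrices by left multiplication, so that $\Delta=\det^n$ up to a scalar. Suppose that $\cO$ is principal, $P=\det^a$ with $\#\cO^\times\mid a$, and $Q=1$. The zeta function of the standard lattice is then a product of Hecke $L$-functions. Its value at $0$ is a rational multiple of $\prod_{r=0}^{n-1}e_{r,a-r}(1_{\widehat\cO})$. All factors are critical when $a\geq n$, and Damerell's theorem gives the period $\Omega^{na}\pi^{-n(n-1)/2}$. This agrees with Definition~\ref{def:crit} and with \eqref{eq:intro}.
\end{exam}

\begin{exam}[Rings of small rank]\label{ex:rings}
In the following table, $G$ is the image in $\GL(V)$ of the group listed, and $\Delta$ is the discriminant up to a scalar.
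\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c}
 \text{rank}&\text{group}&V&N&m\\ \hline
 3&\GL_2&\Sym^3K^2\otimes\det^{-1}&4&1\\
 4&\GL_2\times\GL_3&K^2\otimes\Sym^2K^3&12&4\\
 5&\GL_4\times\GL_5&K^4\otimes\bigwedge^2K^5&40&16
\end{array}
\]
The pairs $(\Delta^a,\Delta^b)$ with $a\geq1$ and $b\geq0$ are critical. We check the stabilizer condition for them.

By \cite{WY}, $\g$ and $V$ are the parts $\g_0$ and $\g_1$ of a grading of the Lie algebra of type $G_2$, $F_4$ or $E_8$. Let $z$ be the grading element, which spans the centre of $\g_0$, and let $\kappa$ be the Killing form. Then $d\nu$ is a nonzero multiple of $\kappa(z,\cdot)$. The condition is clear at $0$. Embed a singular $x\neq0$ in an $\mathfrak{sl}_2$-triple $(x,2z',y)$ with $z'\in\g_0$ and $y\in\g_{-1}$. We have $z'\neq z$, since otherwise $[\g_0,x]=\g_1$. The element $z-z'$ kills $x$, so it is orthogonal to $[x,y]=2z'$. It is semisimple with rational eigenvalues. Hence $\kappa(z,z-z')=\kappa(z-z',z-z')>0$, as required.

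The condition also holds after restriction of scalars from a finite extension of $K$, because over $\C$ the space becomes a product of copies of $V$.
\end{exam}

\section{\bf Eisenstein forms and relative cohomology}

\subsection{Neighbourhoods of the boundary}
This subsection uses the geodesic action of Borel and Serre \cite{BS}, in the spirit of \cite{Gr}. For a nonzero proper subspace $W$, put
\[
 \delta_W(h)=\Bigl(\sum_{0\neq v\in L_W}|v|_h^{-3N}\sum_{0\neq y\in L_W^*}|y|_h^{-3N}\Bigr)^{-1/3N}.
\]
A packing argument gives $c\,\mu_W\mu_W^*\leq\delta_W\leq\mu_W\mu_W^*$, with $c$ independent of $W$. The covariant derivatives of $\log|v|_h$ and $\log|y|_h$ of each positive order are bounded, independently of $W,v,y$, by homogeneity. The same therefore holds for $\log\delta_W$. Also $\delta_{\gamma W}(\gamma h)=\delta_W(h)$ for $\gamma\in\GL(L)$.

By Mahler's transference theorem, $W$ is spanned by vectors of $L$ of length at most $C/\mu_W^*$. So we can fix $T>1$ such that $\delta_W(h)>T/3$ forces $W$ to be the span of the vectors of $L$ of length less than $\mu_W(h)$. For a given $h$, the subspaces with $\delta_W(h)>T/3$ thus form a flag. For a set $\cQ$ of nonzero proper subspaces, ordered by inclusion, put
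\[
 U_W=\{\delta_W>T\},\qquad U_\cQ=\bigcup_{W\in\cQ}U_W.
\]

Let $\Xi_W$ be the vector field on $X$ whose flow multiplies $h$ by $e^{2t}$ on the $h$-orthogonal complement of $W$ and leaves it unchanged on $W$. It is invariant under the stabilizer of $W$ in $\GL_N(\C)$, which is transitive on $X$. So it is bounded together with all its derivatives. Moreover,
\begin{equation}\label{eq:mono}
 \Xi_W\log\delta_W=1,\qquad \Xi_W\log\delta_{W'}\geq0\quad\text{if $W'\subset W$ or $W'\supset W$}.
\end{equation}
Indeed, $\delta_{W'}$ is unchanged by scaling $h$. If $W'\subset W$, the flow fixes the norm on $W'$ and increases it on $V/W'$. If $W'\supset W$, the rescaled flow fixes the norm on $V/W'$ and decreases it on $W'$.

\begin{lemma}\label{lem:nerve}
There are isomorphisms $H_i(X,U_\cQ)\simeq\widetilde H_{i-1}(\cQ)$, compatible with inclusions of the sets $\cQ$.
\end{lemma}
\begin{proof}
An intersection of sets $U_W$ is empty unless the $W$ form a flag. For a flag, \eqref{eq:mono} shows that the forward flow of $\sum\Xi_W$ preserves the intersection and carries any compact subset of $X$ into it. Since $X$ is contractible, so is the intersection. Now apply the nerve theorem.
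\end{proof}

Call a smooth form $\alpha$ on $U_\cQ$ \emph{rapid} if for each $W\in\cQ$ and $r\geq0$ there are $c,C$ with
\begin{equation}\label{eq:rapid}
 |\nabla^r\alpha|\leq C\exp(C\ell-c\,\delta_W)\qquad\text{on }U_W.
\end{equation}

\begin{lemma}\label{lem:homotopy}
There is a linear operator $I$ on rapid forms with $\alpha=dI\alpha+Id\alpha$. It commutes with the stabilizer of $\cQ$ in $\GL(L)$.
\end{lemma}
\begin{proof}
Choose a smooth $\rho:\R\to[0,1]$ equal to $0$ below $T/2$ and to $1$ above $T$. Put $\Xi=\sum_{W\in\cQ}\rho(\delta_W)\Xi_W$. Near any point, the nonzero terms belong to one flag. So $\Xi$ is bounded with all its derivatives. Its flow $\phi_t$ moves points by at most $Ct$, and its derivatives of any fixed order are $O(e^{Ct})$. By \eqref{eq:mono}, $\delta_W(\phi_th)\geq e^t\delta_W(h)$ for $W\in\cQ$, $h\in U_W$ and $t\geq0$. It follows that
\[
 I\alpha=-\int_0^\infty\phi_t^*(\iota_\Xi\alpha)\,dt
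\]
converges and is rapid, and that $\phi_t^*\alpha\to0$. Cartan's formula gives the identity.
\end{proof}

Let $E$ be a closed $(N-1)$-form on $X$ that is rapid on $U_\cQ$, and let $\eta$ be a rapid primitive of $E$ there. The rule $z\mapsto\int_zE-\int_{\partial z}\eta$ defines a class
\[
 [E]\in H^{N-1}(X,U_\cQ;\C).
\]
By Lemma~\ref{lem:homotopy} it is independent of $\eta$, and so it is compatible with shrinking $\cQ$. If a torsion-free group $\Gamma\subset\GL(L)$ preserves $E$ and $\cQ$, the choice $\eta=IE$ defines a class on $(\Gamma\backslash X,\Gamma\backslash U_\cQ)$ that pulls back to $[E]$. We use the same notation for it.

\begin{lemma}\label{lem:stokes}
Let $M\subset X$ be a closed, oriented, totally geodesic submanifold of dimension $N-1$, preserved with its orientation by $\Gamma$. Suppose that there are a finite set $\cW\subset\cQ$ and a subset of $M$ meeting every $\Gamma$-orbit on which $\max_{W\in\cW}\delta_W\geq ce^{c\ell}$. Then $\Gamma\backslash M$ has a fundamental class in $H_{N-1}(\Gamma\backslash X,\Gamma\backslash U_\cQ)$, and
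\[
 \int_{\Gamma\backslash M}E=\langle[E],[\Gamma\backslash M]\rangle.
\]
\end{lemma}
\begin{proof}
The part of $\Gamma\backslash M$ outside $\Gamma\backslash U_\cQ$ is compact. A compact domain $z$ with smooth boundary containing it in its interior represents the fundamental class. Volume growth in $M$ is at most exponential, so $E$ and $\eta$ have integrable norms outside $z$. Apply Stokes's theorem with cutoff functions of bounded gradient that exhaust the complete manifold $\Gamma\backslash M$. It shows that the integral of $E$ outside $z$ is $-\int_{\partial z}\eta$.
\end{proof}

\subsection{The Eisenstein form}
Let $dv$ be Lebesgue measure for $h_0$, and put $\|R\|^2=\pi^{-N}\int|R(v)|^2e^{-h_0(v)}dv$. Define a polynomial $S$ on $V^*(\C)$ by
\[
 S(v^\flat)=\overline{R(v)}/\|R\|^2.
\]
It transforms by $\chi_R^{-1}$ under $G_c$, and hence under $G$. Such polynomials form a line defined over $K$. Expanding in orthonormal coordinates gives $S(\partial)R=1$. Hence $S$ is defined over $K$.

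Let $y_1,\dots,y_N$ be the coordinates on $V^*$ given by the fixed basis of $V$, and put $\varkappa=\sum_r(-1)^{r-1}y_r\,dy_1\cdots\widehat{dy_r}\cdots dy_N$. For $x\neq0$ define
\[
 \xi_x:X\to V^*(\C),\quad\xi_x(h)=\frac{h(\cdot,x)}{h(x)},
 \qquad \omega_x=\overline{Q(x)}\ \xi_x^*(S\varkappa).
\]
Up to normalization these are the forms of \cite[Section~2]{BCG}. The form $\omega_x$ is closed, being the pullback of a holomorphic form of top degree on the affine hyperplane $\{y:y(x)=1\}$. Since $\varkappa$ is killed by contraction with the Euler field, $\omega_x=h(x)^{-k}p(x)$, where $p(x)$ is a polynomial in $\bar x$ with values in $(N-1)$-forms. For $\Phi\in\cS$ and $\mathrm{Re}(s)\gg0$, put
\[
 E(s,\Phi)=\sum_{0\neq x\in V(K)}\Phi(x)\,h(x)^{-Ns}\,\omega_x.
\]
It is invariant under every neat arithmetic subgroup of $G(K)$ that fixes $\Phi$.

Say that $\Phi$ is \emph{cuspidal along $\cQ$} if, for each $W\in\cQ$, the function $\Phi$ vanishes on $W$ and $\widehat\Phi$ vanishes on $W^\perp$. The second condition means that $\Phi$ has integral zero on every coset of $W(\A_f)$. So if $\Phi$ is cuspidal along $\cQ$, then so is $\Phi^\sigma$.

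\begin{prop}\label{prop:decay}
Let $\Phi$ be cuspidal along a nonempty set $\cQ$. Then $E(s,\Phi)$ is entire in $s$, and it is rapid on $U_\cQ$, locally uniformly in $s$. The form $E(0,\Phi)$ is closed.
\end{prop}
\begin{proof}
Write $\Gam$ for the gamma function. We have
\[
 \Gam(k+Ns)E(s,\Phi)=\int_0^\infty\Theta_t\,t^{k+Ns}\frac{dt}t,
 \qquad\Theta_t=\sum_x\Phi(x)p(x)e^{-th(x)}.
\]
In an orthonormal frame at $h$, the components of $\nabla^r\Theta_t$ are sums of the same shape. There $p$ is replaced by polynomials in $t,x,\bar x$ of bounded degree, with coefficients $O(e^{C\ell})$.

Fix $W\in\cQ$. Each contributing $x$ lies in a fixed lattice and outside $W$, so $h(x)\geq c\mu_W^2$. Thus
\[
 |\nabla^r\Theta_t|\leq Ce^{C\ell}(t+t^{-1})^C\exp(-ct\mu_W^2).
\]
After Poisson summation, each contributing $y\in V^*(K)$ lies in a fixed lattice and outside $W^\perp$, so its length is at least $c\mu_W^*$. This gives the same bound with $\exp(-c\mu_W^{*2}/t)$ as the last factor. The geometric mean of the two bounds has last factor $\exp(-c(t\mu_W^2+\mu_W^{*2}/t))$. Now $t\mu_W^2+\mu_W^{*2}/t\geq2\delta_W$, and both $\mu_W$ and $\mu_W^*$ are at least $ce^{-C\ell}$. So the integral converges for all $s$ and satisfies \eqref{eq:rapid}.

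Finally, $dE(s,\Phi)=-Ns\sum_x\Phi(x)h(x)^{-Ns-1}\,dh(x)\wedge\omega_x$. The last series is entire by the same argument, so $dE(0,\Phi)=0$.
\end{proof}

\section{\bf Periods and the archimedean computation}

\subsection{Modular symbols}
For a basis $\mathbf e=(e_1,\dots,e_N)$ of $V(K)$, let $\cA_{\mathbf e}$ be the set of nonzero proper coordinate subspaces. Its order complex is an $(N-2)$-sphere, the \emph{apartment} of $\mathbf e$. Let $x_r$ be the coordinates in this basis. The \emph{modular symbol} $F_{\mathbf e}\subset X$ is the flat consisting of the forms $\sum t_r|x_r|^2$, with a chosen orientation.

On $F_{\mathbf e}$ we have $\max_{W\in\cA_{\mathbf e}}\delta_W\geq ce^{c\ell}$, as one sees by taking the largest gap between consecutive $\log t_r$. So Lemma~\ref{lem:stokes} applies to $F_{\mathbf e}$, with the trivial group. The following calculation is the one that produces the Dedekind sums of \cite{BCG}.

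\begin{prop}\label{prop:flat}
For $\Phi$ cuspidal along $\cA_{\mathbf e}$, put
\[
 D_{\mathbf e}(\Phi)=(2\pi i)^j\,\Omega^{-j-k}\int_{F_{\mathbf e}}E(0,\Phi).
\]
Then $\sigma(D_{\mathbf e}(\Phi))=D_{\mathbf e}(\Phi^\sigma)$ for all $\sigma\in\Aut(\C/H)$.
\end{prop}
\begin{proof}
If $\Phi(x)\neq0$, then every $x_r$ is nonzero. The functions $u_r=t_r|x_r|^2/h(x)$ identify $F_{\mathbf e}$ with the open simplex $\sum u_r=1$. We have
\[
 \xi_x(h)(e_r)=u_r/x_r,\qquad h(x)^{-N}=\tau^{-1}\prod_ru_r|x_r|^{-2},
\]
where $\tau=\prod t_r$ is constant on $F_{\mathbf e}$. Expand $Q$ and $S$ into monomials and use Dirichlet's integral. This gives
\[
 \int_{F_{\mathbf e}}h(x)^{-Ns}\omega_x
 =\tau^{-s}\sum_{a,b}\kappa_{a,b}\,\frac{\prod_r\Gam(b_r+s)}{\Gam(k+Ns)}
 \prod_r\frac{\bar x_r^{\,a_r}}{x_r^{\,b_r}|x_r|^{2s}}.
\]
Here $\kappa_{a,b}\in K$ is independent of $x$, and the indices satisfy $a_r\geq0$, $b_r\geq1$, $\sum a_r=j$ and $\sum b_r=k$.

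Write $\Phi$ as a finite sum of products $\prod\varphi_r(x_r)$, and sum over $x$ for $\mathrm{Re}(s)\gg0$. Both sides continue to $s=0$, the left side by Proposition~\ref{prop:decay}. Each product contributes
\[
 \sum_{a,b}\kappa_{a,b}\frac{\prod_r(b_r-1)!}{(k-1)!}\prod_re^\natural_{a_r,b_r}(\varphi_r)
\]
to $D_{\mathbf e}(\Phi)$. Now apply Proposition~\ref{prop:dam}.
\end{proof}

\subsection{The integral over the locally symmetric space}
Let $n_G$ be the order of the stabilizer in $G(\C)$ of a regular vector.

\begin{prop}\label{prop:orbit}
Let $\Gamma$ be a neat arithmetic group fixing $\Phi\in\cS$. For $\mathrm{Re}(s)\gg0$, and for a suitable orientation of $Y$,
\[
 \int_{\Gamma\backslash Y}E(s,\Phi)=J(s)\,\zeta_\Gamma(s,\Phi),
\]
with both sides absolutely convergent. The function $J$ is meromorphic on $\C$ and holomorphic at $0$, and
\[
 J(0)=\frac{n_G\,(2\pi i)^N}{(k-1)!\ \Pi_G}.
\]
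\end{prop}
\begin{proof}
Choose a real basis $Z_1=\mathrm{Id},Z_2,\dots,Z_N$ of $i\,\mathrm{Lie}(G_c)$, with $Z_2,\dots,Z_N$ of trace zero. It is a complex basis of $\g(\C)$. Put $\beta=\omega_G(Z_1,\dots,Z_N)$, so that $\det(Z_1v,\dots,Z_Nv)=\beta\Delta(v)$. The curves $\exp(-tZ_r/2)h_0$, for $r\geq2$, give a frame of $Y$ at $h_0$. Let $dy$ be the invariant volume form with value one on this frame.

Along the $r$-th curve, $h(\cdot,v)$ has derivative $(Z_rv)^\flat$. So the value of $\xi_v^*(S\varkappa)$ on the frame is
\[
 S(v^\flat)\ \overline{\beta\Delta(v)}\ h_0(v)^{-k}.
\]
Now let $h=gh_0$ with $\det g=1$, and put $v=g^{-1}x$. Then $g^*\omega_x=\overline{Q(x)}\chi_R(g)^{-1}\xi_v^*(S\varkappa)$. In particular, $\omega_x$ restricts to zero on $Y$ if $x$ is singular. If $x$ is regular, then $\chi_R(g)^{-1}=R(v)/R(x)$ and $\Delta(v)=\Delta(x)$. Hence, on $Y$,
\begin{equation}\label{eq:restriction}
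 h(x)^{-Ns}\omega_x=\frac{\overline{Q(x)}}{P(x)|\Delta(x)|^{2s}}\cdot
 \frac{\bar\beta}{\|R\|^2}\,\frac{|P(v)|^2|\Delta(v)|^{2s}}{h_0(v)^{k+Ns}}\,dy.
\end{equation}

Let $J(s)$ be the integral over $Y$ of the second factor. Euler's integral for the gamma function gives
\[
 J(s)=\frac{\bar\beta}{\|R\|^2\,\Gam(k+Ns)}\int_{G(\C)/G_c}|P(v)|^2|\Delta(v)|^{2s}e^{-h_0(v)}\,d\dot g,
 \qquad v=g^{-1}x,
\]
where $d\dot g$ gives volume one to the frame $(Z_r/2)_r$. Let $dg$ be the Haar measure giving volume one to the frame $(Z_r/2,iZ_r)_r$. The corresponding volume of $G_c$ is $\pm\Pi_G/(i^N\beta)$. The map $g\mapsto v$ is a covering of $V^{\reg}(\C)$ of degree $n_G$, and it pulls $dv$ back to $2^{-N}|\beta\Delta(v)|^2dg$. Therefore, up to a sign that we absorb in the orientation,
\[
 J(s)=\frac{n_G(2i)^N}{\Pi_G\,\Gam(k+Ns)\,\|R\|^2}\int_{V(\C)}|R(v)|^2|\Delta(v)|^{2s}e^{-h_0(v)}dv.
\]
The last integral converges near $s=0$ and continues meromorphically \cite{At}. At $s=0$ it equals $\pi^N\|R\|^2$.

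It remains to justify unfolding. Combine Lemma~\ref{lem:red}(3) with the bound $h(x)\geq e^{-C\ell(h)}h_0(x)$. This gives $h(x)\geq ce^{c\ell(h)}h_0(x)^c$ for $h\in\mathfrak F$ and all regular $x\in V(K)$ in the support of $\Phi$. So for $\mathrm{Re}(s)\gg0$ the sum of the absolute values of the terms is integrable over $\mathfrak F$. Fubini's theorem and \eqref{eq:restriction} give the identity, together with the absolute convergence of $\zeta_\Gamma(s,\Phi)$.
\end{proof}

\section{\bf Combinatorial lemma and generation by modular symbols}

Fix distinct primes $\p$ and $\q$ of $K$, both split over $\Q$, with $\#(\cO/\p)>2^{2^N}$. Let
\[
 B=x_0+\Lambda\subset V(K_\p),\qquad B^*=y_0+\Lambda^*\subset V^*(K_\q)
\]
be cosets of lattices, neither containing $0$. Say that a subspace $W$ \emph{avoids $B$} if $W(K_\p)\cap B=\emptyset$, and that it \emph{detects $B^*$} if $W^\perp(K_\q)\cap B^*=\emptyset$. The first property passes to smaller subspaces, and the second to larger ones. Let
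\[
 \cP=\cP(B,B^*)=\{W:\ W\text{ avoids $B$ and detects }B^*\}.
\]
Its elements are nonzero and proper. A basis $\mathbf e$ is \emph{admissible} if $\cA_{\mathbf e}\subset\cP$. The next lemma is a version for $\cP$ of the Solomon--Tits theorem.

\begin{lemma}[\bf Combinatorial lemma]\label{lem:comb}
One has $\widetilde H_i(\cP)=0$ for $i<N-2$. The group $\widetilde H_{N-2}(\cP)$ is generated by the apartments of admissible bases.
\end{lemma}
\begin{proof}
We begin with two local facts. Say that a vector detects $B^*$ if no element of $B^*$ vanishes on it.

(a) \emph{If $W$ detects $B^*$, then so do all vectors in some nonempty open subset of $W(K_\q)$.} Let $\Lambda'\subset V(K_\q)$ be the lattice dual to $\Lambda^*$. If $y_0$ were integral on the direct summand $\Lambda'\cap W(K_\q)$, it would agree on $W$ with an element of $\Lambda^*$, and $B^*$ would meet $W^\perp(K_\q)$. So the set of $e\in\Lambda'\cap W(K_\q)$ with $y_0(e)\notin\cO_\q$ is nonempty. It is open, and its elements detect $B^*$. This applies in particular to $W=V$.

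(b) \emph{Given at most $2^{2^N}$ subspaces $W$ of dimension at most $N-2$ that avoid $B$, there is a nonempty open set of $f\in V(K_\p)$ such that no $W(K_\p)+K_\p f$ meets $B$.} For one $W$, let $\overline\Lambda$ be the image of $\Lambda$ in $(V/W)(K_\p)$. The image of $x_0$ is $\lambda v$, with $v$ primitive in $\overline\Lambda$ and $\lambda\notin\cO_\p$. It suffices to take $f\in\Lambda$ such that $f$ and $v$ are linearly independent in $\overline\Lambda/\p\overline\Lambda$. As $\overline\Lambda$ has rank at least two, this excludes a proper subspace of $\Lambda/\p\Lambda$. Fewer than $\#(\cO/\p)$ proper subspaces cannot cover that space.

Call a set of vectors in $V(K)$ \emph{good} if it is linearly independent, each of its vectors detects $B^*$, and each subset with at most $N-1$ elements spans a subspace avoiding $B$. Each such nonempty subset then spans an element of $\cP$. A good set with $N$ elements is an admissible basis.

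Let $z$ be a reduced $i$-cycle of $\cP$, with $i\leq N-2$. It is supported on a finite $i$-dimensional subcomplex $\Sigma$ of the order complex. By (a), for each vertex $W$ of $\Sigma$ we can choose $e_W\in W$ that detects $B^*$ and lies in no vertex of $\Sigma$ properly contained in $W$. For each simplex $\tau$ of $\Sigma$, the set $\{e_W:W\in\tau\}$ is then independent and lies in the largest member of $\tau$. So it is good.

We cannot simply cone off $\Sigma$ with one more vector, because (b) permits only boundedly many conditions. Instead, let $D$ be the barycentric subdivision of the cone on $\Sigma$, relative to $\Sigma$. It has one new vertex $[\tau]$ for each simplex $\tau$ of $\Sigma$, the empty simplex giving the apex. Its simplices are
\[
 \tau_0\cup\{[\tau_1],\dots,[\tau_r]\},\qquad\tau_0\subseteq\tau_1\subsetneq\dots\subsetneq\tau_r,\quad r\geq0,
\]
and they have at most $i+2\leq N$ vertices. We assign a vector $f_\tau$ to $[\tau]$, by induction on $\#\tau$, so that every simplex of $D$ is labelled by distinct vectors forming a good set.

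At the step $\tau$, the new simplices have the form $\epsilon\cup\{[\tau]\}$, where $\epsilon$ has already been labelled. The vertices of $\epsilon$ are among the $W\in\tau$ and the $[\tau']$ with $\tau'\subsetneq\tau$. So there are at most $2^{2^N}$ such $\epsilon$, and their collection is closed under taking faces. We require three things:
\begin{enumerate}
\item $f_\tau$ detects $B^*$;
\item $f_\tau$ and $\epsilon$ span a subspace avoiding $B$ whenever $\#\epsilon\leq N-2$;
\item $f_\tau$ is not in the span of any $\epsilon$.
\end{enumerate}
The first holds on a nonempty $\q$-adic open set by (a), and the second on a nonempty $\p$-adic open set by (b). The third excludes finitely many proper subspaces. Weak approximation provides $f_\tau\in V(K)$.

Taking spans now gives an order-preserving map to $\cP$ from the poset of nonempty simplices of $D$ with at most $N-1$ vertices. On $\Sigma$ it is bounded above by the map sending a flag to its largest member. It is therefore homotopic there to the inclusion of $\Sigma$. Since $D$ is contractible, $z$ bounds an $(i+1)$-chain of $D$. If $i<N-2$, our map is defined on this chain, so $z$ bounds in $\cP$. If $i=N-2$, then $z$ is a sum of boundaries of $(N-1)$-simplices of $D$, and each of these boundaries maps to the apartment of an admissible basis.
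\end{proof}

For the full Tits building, the following consequence is due to Ash and Rudolph \cite{AR}.

\begin{cor}\label{cor:gen}
Let $\Gamma\subset\GL(L)$ be torsion-free and preserve $\cP$. Then $H_{N-1}(\Gamma\backslash X,\Gamma\backslash U_\cP;\Q)$ is spanned by the images of the classes $[F_{\mathbf e}]$, with $\mathbf e$ admissible.
\end{cor}
\begin{proof}
By Lemmas~\ref{lem:nerve} and~\ref{lem:comb}, $H_i(X,U_\cP)=0$ for $i<N-1$. The Cartan--Leray spectral sequence then shows that $H_{N-1}(X,U_\cP;\Q)$ maps onto the group in question. By the same lemmas, it is spanned by the images of the lines $H_{N-1}(X,U_{\cA_{\mathbf e}};\Q)$, with $\mathbf e$ admissible.

The fields $\Xi_W$, for $W\in\cA_{\mathbf e}$, are tangent to $F_{\mathbf e}$. So the proof of Lemma~\ref{lem:nerve} applies to $F_{\mathbf e}$, and it identifies this line with $H_{N-1}(F_{\mathbf e},F_{\mathbf e}\cap U_{\cA_{\mathbf e}};\Q)$. In particular the compact set $F_{\mathbf e}\setminus U_{\cA_{\mathbf e}}$ is nonempty. Hence the fundamental class is nonzero and spans the line.
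\end{proof}

\section{\bf Main theorem}

\subsection{The algebraicity theorem}
Define the period
\[
 \Omega(P,Q)=\Omega^{j+k}\,(2\pi i)^{-j-N}\,\Pi_G.
\]
By \eqref{eq:PiG}, it equals $\Omega^{j+k}(2\pi i)^{-j-m}$ up to a factor in $\overline\Q^\times$, and up to a factor in $K^\times$ if $G$ is split.

\begin{thm}\label{thm:main}
Let $V$ be a $K$-vector space of dimension $N\geq2$. Let $G\subset\GL(V)$ be a connected reductive $K$-group of dimension $N$ that contains the scalars and has an open orbit. Suppose that $(P,Q)$ is critical and satisfies the stabilizer condition. Then, for every $\Phi\in\cS$, the function $\zeta(s,\Phi)$ continues meromorphically to $\C$ and is holomorphic at $s=0$. The numbers $\zeta^\natural(\Phi)=\zeta(0,\Phi)/\Omega(P,Q)$ satisfy
\begin{equation}\label{eq:main}
 \sigma\bigl(\zeta^\natural(\Phi)\bigr)=\zeta^\natural(\Phi^\sigma),\qquad\sigma\in\Aut(\C/H).
\end{equation}
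In particular, $\zeta^\natural(\Phi)$ is algebraic if $\Phi$ has algebraic values. It lies in $H$ if $\Phi$ has values in $H$ and is invariant under $\widehat\cO^\times$.
\end{thm}

\begin{cor}\label{cor:rings}
Let $(G,V)$ be one of the three spaces of Example~\ref{ex:rings}. Let $\Gamma$ be an arithmetic group preserving an $\cO$-lattice $L'\subset V(K)$. Let $a\geq1$ and $b\geq0$ be such that $\overline{\disc}^{\,b}/\disc^a$ is $\Gamma$-invariant. Then
\[
 \sum_{\substack{x\in\Gamma\backslash L'\\ \disc(x)\neq0}}
 \frac{1}{\#\Gamma_x}\,\frac{\overline{\disc(x)}^{\,b}}{\disc(x)^a\,|\disc(x)|^{2s}}\Bigg|_{s=0}
 \in\ H\cdot\frac{\Omega^{N(a+b)}}{(2\pi i)^{Nb+m}},
\]
where $(N,m)$ is $(4,1)$, $(12,4)$ or $(40,16)$. In particular \eqref{eq:gauss} holds.
\end{cor}
\begin{proof}
These groups are split, so the first assertion is the theorem for the characteristic function of $L'\otimes\widehat\cO$. For $K=\Q(i)$ we have $H=K$, and we may take $\Omega=\varpi$. Cubic rings over $\Z[i]$ correspond to $\GL_2(\Z[i])$-orbits of integral binary cubic forms, compatibly with discriminants and automorphism groups \cite{GL}. The discriminant is well defined up to sign. The series in \eqref{eq:gauss} converges absolutely for $a>2$ by \cite{DW}. Its sum is real, because complex conjugation permutes the orbits.
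\end{proof}

\subsection{Strategy of the proof}
Let $\cS^0\subset\cS$ be the span of the functions $\Phi_\p\otimes\Phi_\q\otimes\Phi^{\p\q}$ for which both $\Phi_\p$ and $\widehat\Phi_\q$ are supported on regular vectors. It is stable under $G(\A_f)$. Test functions that vanish on the singular set together with their Fourier transforms are familiar from proofs of the functional equation \cite{SS}. Smoothing at auxiliary primes is likewise a standard device for Eisenstein cocycles (\cite{CD}, \cite{BCG}).

In \S\ref{sec:special} we prove the theorem on $\cS^0$ by comparing the two integrals of Section~5. The stabilizer condition is not used there. In \S\ref{sec:remove} we use it to show that an equivariant functional on $\cS$ is determined by its restriction to $\cS^0$. This step follows the orbit-by-orbit method used for $p$-adic functional equations in \cite{Sa}.

\subsection{Test functions with regular support}\label{sec:special}

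\begin{prop}\label{prop:special}
Let $(P,Q)$ be critical and let $\Phi\in\cS^0$. Then $\zeta(s,\Phi)$ and $\zeta(s,\Phi^\sigma)$ are meromorphic on $\C$ and holomorphic at $0$, and \eqref{eq:main} holds.
\end{prop}
\begin{proof}
By additivity we may assume that $\Phi$ is a product, with $\Phi_\p$ supported in a lattice coset $B$ and $\widehat\Phi_\q$ in a lattice coset $B^*$, both consisting of regular vectors. Then $\Phi$ and $\Phi^\sigma$ are cuspidal along $\cP=\cP(B,B^*)$. Choose a neat congruence subgroup $\Gamma\subset G(K)$ that preserves $L$, $B$, $B^*$ and $\Phi$. It also preserves $\Phi^\sigma$.

By Lemma~\ref{lem:red}(1), the finite set $\cW$ is contained in $\cP$. By Lemma~\ref{lem:red}(2) and Proposition~\ref{prop:decay}, the integral of $E(s,\Phi)$ over $\Gamma\backslash Y$ is entire in $s$. Proposition~\ref{prop:orbit} now gives the continuation of $\zeta(s,\Phi)$, and holomorphy at $0$ follows from $J(0)\neq0$.

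Lemma~\ref{lem:stokes} applies to $Y$. By Corollary~\ref{cor:gen}, there is a finite relation
\[
 [\Gamma\backslash Y]=\sum_{\mathbf e}n_{\mathbf e}\,[F_{\mathbf e}]
 \quad\text{in }H_{N-1}(\Gamma\backslash X,\Gamma\backslash U_\cP;\Q),
\]
with admissible bases $\mathbf e$ and $n_{\mathbf e}\in\Q$. Pair it with $[E(0,\Phi)]$. Using Lemma~\ref{lem:stokes} on both sides, and the value of $J(0)$, we obtain
\begin{equation}\label{eq:formula}
 \zeta^\natural(\Phi)=\frac{(k-1)!}{n_G\,[\Gamma_0:\Gamma]}\sum_{\mathbf e}n_{\mathbf e}\,D_{\mathbf e}(\Phi).
\end{equation}
The same argument applies to $\Phi^\sigma$, with the same bases and coefficients. Proposition~\ref{prop:flat} gives \eqref{eq:main}.
\end{proof}

\subsection{Removal of the auxiliary conditions}\label{sec:remove}
Let $\Psi$ be the set of smooth characters of $G(\A_f)$ whose restriction to $G(K)$ is $\chi$. For $\psi\in\Psi$, put $\psi_s=\psi\,|\det|_f^s$.

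\begin{lemma}\label{lem:char}
Let $z$ be a linear functional on $\cS$ with $z(\gamma\Phi)=\chi(\gamma)|\det\gamma|_f^s\,z(\Phi)$ for $\gamma\in G(K)$. Then $z=\sum_{\psi\in\Psi}z_\psi$, where $z_\psi(g\Phi)=\psi_s(g)z_\psi(\Phi)$ for $g\in G(\A_f)$. For a given $\Phi$, only the $\psi$ in a finite set independent of $s$ contribute. Each $z_\psi(\Phi)$ is an average of finitely many numbers $\psi_s(g)^{-1}z(g\Phi)$, with the elements $g$ independent of $s$.
\end{lemma}
\begin{proof}
Let $G^{\rm sc}$ be the simply connected cover of the derived group. The image $G'$ of $G^{\rm sc}(\A_f)$ contains the commutators of $G(\A_f)$. Let $U$ be a compact open subgroup fixing $\Phi$, with $G(K)\cap U$ neat. By strong approximation, $G'U$ is the product of $U$ and the image of $G^{\rm sc}(K)$. Hence $\chi$ is trivial on $G(K)\cap G'U$, and $G(K)U=G(K)G'U$ is a normal subgroup with finite abelian quotient. So $\chi$ extends to characters $\psi$ of the abelian group $G(\A_f)/G'U$. Define $z_\psi(\Phi)$ as the average of $\psi_s(g)^{-1}z(g\Phi)$ over $G(\A_f)/G(K)U$. This does not change when $U$ shrinks. The assertions follow from orthogonality of characters.
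\end{proof}

Let $\cR$ be the ring of meromorphic functions on $\C$ that are holomorphic at $0$. We regard $\psi_s$ as a character with values in $\cR^\times$.

\begin{lemma}\label{lem:local}
Assume the stabilizer condition, and let $\psi\in\Psi$. Then $\cS\otimes\cR$ is generated over $\cR$ by $\cS^0$ and the elements $g\Phi-\psi_s(g)\Phi$, with $g\in G(\A_f)$ and $\Phi\in\cS$.
\end{lemma}
\begin{proof}
First let $g\in G(K_\p)$ satisfy $\mathrm{ord}_\p\,\nu(g)\neq0$. We claim that $\psi(g)$ is not real. As in the previous proof, some power $g^n$, with $n>0$, equals $\gamma u$, where $\gamma\in G(K)$ and $u$ lies in a compact open subgroup killed by $\psi$. Then
\[
 \psi(g)^n=\chi(\gamma)=|\chi_Q(\gamma)|^2/\nu(\gamma).
\]
The element $\nu(\gamma)\in K^\times$ generates a nontrivial power of the split prime $\p$. It is therefore not real, which proves the claim.

Let $V^{\rm sing}$ be the singular set, and let $x\in V^{\rm sing}(K_\p)$. By the stabilizer condition, $\nu$ is nontrivial on a $K_\p$-split torus in $G_x$. So $G_x(K_\p)$ contains an element $g$ as above. The $\psi_s$-coinvariants of $C_c^\infty(G(K_\p)x)\otimes\cR$ are killed by $\psi_s(g)-\delta(g)$, where $\delta$ is a modulus character of $G_x(K_\p)$. Since $\delta(g)>0$, this is a unit of $\cR$. So the coinvariants vanish on every singular orbit.

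We now use \cite[Theorem~6.9]{BZ}: for a constructive action on an $l$-sheaf, if no orbit carries a nonzero invariant distribution, then neither does the whole space. Algebraic actions are constructive \cite[6.15]{BZ}. Apply this to the constant sheaf $\cR$ on $V^{\rm sing}(K_\p)$, with the action twisted by $\psi_s^{-1}$. It shows that the $\psi_s$-coinvariants of $C_c^\infty(V^{\rm sing}(K_\p))\otimes\cR$ vanish. Hence the functions with regular support span the coinvariants of $C_c^\infty(V(K_\p))\otimes\cR$.

The same argument applies to $V^*(K_\q)$. The Fourier transform changes the character only by a power of $|\det|_\q$, which is positive. Applying the two statements in succession proves the lemma.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:equiv} and Lemma~\ref{lem:char}, we have $\zeta(s,\Phi)=\sum_\psi\zeta_\psi(s,\Phi)$ for $\mathrm{Re}(s)\gg0$. Lemma~\ref{lem:local} gives a finite expression
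\[
 \zeta_\psi(s,\Phi)=\sum_rf_r(s)\,\zeta_\psi(s,\Phi_r),\qquad f_r\in\cR,\quad\Phi_r\in\cS^0.
\]
Since $\cS^0$ is stable under $G(\A_f)$, Proposition~\ref{prop:special} shows that each $\zeta_\psi(s,\Phi_r)$ lies in $\cR$. Hence so does $\zeta(s,\Phi)$.

Fix $\sigma\in\Aut(\C/H)$ and put
\[
 z(\Phi)=\zeta^\natural(\Phi)-\sigma^{-1}\bigl(\zeta^\natural(\Phi^\sigma)\bigr).
\]
This functional is $\C$-linear. We have $(\gamma\Phi)^\sigma=\gamma(\Phi^\sigma)$ and $\chi(\gamma)\in K$, so $z(\gamma\Phi)=\chi(\gamma)z(\Phi)$ for $\gamma\in G(K)$. By Proposition~\ref{prop:special}, $z$ vanishes on $\cS^0$. So does each component $z_\psi$ of Lemma~\ref{lem:char}. Evaluating Lemma~\ref{lem:local} at $s=0$ gives $z_\psi=0$. This proves \eqref{eq:main}.

If $\Phi$ has algebraic values, there are only finitely many functions $\Phi^\sigma$. Then $\zeta^\natural(\Phi)$ has finitely many conjugates under $\Aut(\C/H)$, so it is algebraic. If $\Phi$ has values in $H$ and is $\widehat\cO^\times$-invariant, then $\Phi^\sigma=\Phi$ for all $\sigma$, and $\zeta^\natural(\Phi)\in H$.
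\end{proof}

\end{document}
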